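# Finite-time contact of an elastic plate with a wall in a three-dimensional viscous fluid with no slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the three-dimensional Navier–Stokes equations between a flat wall and a linearly elastic plate, damped or undamped, with no-slip conditions on both. For every $k$ we construct a body force, of class $C^k$ up to and including the final time, that drives the system from rest to contact in finite time. The velocity stays bounded. Thus no slip does not prevent contact in three dimensions.

## 1. Introduction

Let $\mathbf r\in\mathbb T^2$ and $r=|\mathbf r|$. The fluid occupies $\{0<z<h(\mathbf r,t)\}$, and

$$
\begin{aligned}
&\rho_f(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)-\mu\Delta\mathbf u+\nabla p=\mathbf f,\qquad \operatorname{div}\mathbf u=0,\\
&\mathbf u|_{z=0}=0,\qquad \mathbf u|_{z=h}=h_t\,e_3,\\
&\rho_sh_{tt}-\beta\Delta h-\gamma\Delta h_t+\alpha\Delta^2h=-e_3\cdot\big(\mu(\nabla\mathbf u+\nabla\mathbf u^T)-pI\big)(-\nabla h,1).
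\end{aligned}\tag{1}
$$

Here $\rho_f,\rho_s,\mu,\alpha>0$ and $\beta,\gamma\ge0$. The question is whether $h$ can vanish in finite time.

**Known results.** In two dimensions, Grandmont and Hillairet [2] excluded contact for a damped beam. For the undamped beam, Casanova, Grandmont and Hillairet [1] built global weak solutions that allow for contact, and Schwarzacher and Su [3] proved regularity up to contact. Liu [4] has now shown that contact does not occur in the unforced two-dimensional problem.

In three dimensions, weak solutions exist up to contact [5]. Bukal, Kukavica, Li and Muha excluded contact when the energy is small relative to the squared mean height [7]. In [6] they allow $L^2$ forces and exclude contact under the a priori assumptions

$$\mathbf u\in H^1_tL^2,\qquad h\in L^\infty_tH^{10/3}\cap H^1_tH^1. \tag{2}$$

Contact of a beam is known under Navier slip [8]. With no slip, a rigid ball does not reach a plane [9], although grazing collisions [10] and collisions of rough bodies [11] occur. I know of no earlier example of contact for (1).

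**Theorem.** *Let $k\in\mathbb N$ and $T,h_*,r_*>0$. There are a force $\mathbf f\in C^k([0,T]\times\mathbb T^2\times\mathbb R)$ and a classical solution of (1) on $[0,T)$, with $h>0$, such that:*

1. *$h=h_*$, $\mathbf u=0$ and $\mathbf f=0$ for $t$ near $0$, and also for $r\ge r_*$.*
2. *$h$ extends continuously to $t=T$, where it vanishes exactly at $\mathbf r=0$. For some $n\in(0,1)$ and $M=(2+1/n)/3$,*
$$\log\frac1{h(0,t)}\asymp (T-t)^{-n}\ \ (t\to T),\qquad h(\mathbf r,T)\asymp r^2|\log r|^M\ \ (r\to0).$$
3. *$\|\mathbf u\|_\infty$, $\|\partial_t\mathbf u\|_\infty$, $\|\nabla \mathbf u\|_{L^2}$, $\|h_t\|_{H^2}$ and, for every $s<3$, $\|h\|_{H^s}$ are bounded on $[0,T)$.*

So the theorem of [6] cannot be made unconditional: it fails if $10/3$ in (2) is replaced by any $s<3$. By item 1, the example also works for a clamped plate on a bounded container. The force depends on $k$. I do not treat $C^\infty$ forces or $\mathbf f=0$.

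**Idea of the proof.** Put $x=\log(1/r)$, and let $\tau$ be a multiple of $T-t$. We look for
$$h\approx\varepsilon(\tau)+r^2\kappa(x,\tau),$$
where the two terms are comparable at a *core* $x=\xi(\tau)$. To leading order,
$$\kappa_\tau=\kappa^3\kappa_{xx},\qquad \xi_\tau=\kappa^2\kappa_x. \tag{3}$$
Section 3 gives solutions of (3) for which $\xi\to\infty$ as $\tau\to0$.

The relative error in (3) is $1/x$, whereas a $C^k$ force requires an error $e^{-Nx}$. Sections 4 and 5 close this gap. The final profile is given long plateaus, along which tiny oscillations in certain frequency bands are strongly amplified. Other frequencies are moved into those bands by the mean value property in the complex frequency variable. Section 6 inserts the core.

Constructing a singular solution first and then making its residual regular is the strategy of the forced blow-up constructions [12, 13]. I also use Angenent's parameter trick [14], Dyn'kin's almost analytic extensions [15], and optimal truncation as in Neishtadt [16]. The frequency averaging is modelled on Hörmander's pseudoconvexity condition [17]. Standard parabolic estimates are in [18].

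Throughout, $\partial=\partial_x$ at fixed $\tau$, and $\chi$ denotes various smooth cutoffs.

## 2. Reduction to a scalar equation

Let $V(r,t)$ be given, with $h=V_r/r>0$. Put $\mathbf J=-V_t\,\mathbf r/r^2$, so that $\operatorname{div}\mathbf J=-h_t$. Call a horizontal field $\mathbf U$ *admissible* if it vanishes at $z=0$ and $z=h$, and $\int_0^h\mathbf U\,dz=\mathbf J$. Then
$$\mathbf u=\Big(\mathbf U,\,-\int_0^z\operatorname{div}\mathbf U\Big)$$
is solenoidal and satisfies both no-slip conditions.

Define $p=\alpha\Delta^2h+\pi[\mathbf U]$ by the unforced vertical momentum equation, with its value at $z=h$ given by the plate equation. Then (1) holds with the horizontal force
$$\mathbf f=\alpha\nabla\Delta^2h+\mathbf R[\mathbf U]-\mu\partial_z^2\mathbf U,\qquad 
\mathbf R[\mathbf U]=\nabla_{\mathbf r}\pi[\mathbf U]+\rho_f(\partial_t+\mathbf u\cdot\nabla)\mathbf U-\mu\Delta_{\mathbf r}\mathbf U.$$

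Define admissible fields $\mathbf U_i$ and $z$-independent fields $\mathbf P_i$ by
$$\mu\partial_z^2\mathbf U_0=\mathbf P_0=-12\mu\mathbf J/h^3,\qquad \mu\partial_z^2\mathbf U_i=\mathbf P_i+\mathbf R[\mathbf U_{i-1}].$$
The flux condition determines $\mathbf P_i$. All these fields are polynomials in $z$, $h^{-1}$ and derivatives of $h$ and $\mathbf J$.

Give $\mathbf r,z,h,\mathbf J,t$ the weights $1,2,2,3,0$. Then $\mathbf U_0$ has weight $1$, and $\mathbf R[\mathbf U_0]$ has weight at least $-1$. A change of weight $j$ in $\mathbf U$ changes $\mathbf R$ by terms of weight at least $j-2$, and integrating twice in $z$ adds $4$. Taking $\mathbf U=\mathbf U_{k+2}$, we get
$$\mathbf f=\alpha\nabla\Delta^2h-\mathbf P_{k+2}+(\text{terms of weight}\ge 2k+3), \tag{4}$$
and $\mathbf P_{k+2}-\mathbf P_0$ has weight at least $-1$.

Now set $\tau=\frac{8\alpha}{3\mu}(T-t)$ and $V=r^4v(x,\tau)/4$. Then $h=r^2\kappa$ with $\kappa=(1-\partial/4)v$. Since $\partial_r\Delta^2h=-r^{-3}(\partial+2)\partial^2(\partial-2)^2\kappa$,
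$$\alpha\nabla\Delta^2h-\mathbf P_{k+2}=-8\alpha r^{-3}\mathcal E(v)\,e_r,\qquad 
\mathcal E(v)=A(\partial)v-\kappa^{-3}v_\tau-\mathcal N(v), \tag{5}$$
where
$$A(b)=b^2(1+b/2)(1-b/2)^2(1-b/4).$$
The term $\mathcal N$ is a finite sum of terms $e^{-jx}\mathcal N_j$ with $j\ge2$, where each $\mathcal N_j$ is a polynomial in $\kappa^{-1}$ and derivatives of $v$. Our task is to make $\mathcal E$ of size $e^{-Nx}$.

## 3. The leading profile

For $0<n<1$ put
$$M=(2+1/n)/3,\qquad \sigma=x\tau^n,\qquad \zeta=\tau x^{1/n}.$$
Given $Q>1$, call a function *self-similar* if $\kappa(Qx,Q^{-1/n}\tau)=Q^M\kappa(x,\tau)$. The region $\{x>0,\ 0\le\sigma\le1\}$ is compact modulo this scaling.

Let $K_0>0$ solve $K_0''=-1/(3K_0^2)$ on $(0,4/3)$ and vanish at both ends. It is strictly concave, has its maximum at $2/3$, and satisfies $K_0\le C\sigma^{2/3}$.

**Lemma 1.** *For small $\eta$ and $n\le n_0(\eta)$ there is $c_n>0$ with the following property. Let $\kappa_0>c_nx^M$ be real analytic on $(0,\infty)$, with $\kappa_0(Qx)=Q^M\kappa_0(x)$. Then $\bar\kappa_\tau=\bar\kappa^3\bar\kappa_{xx}$, $\bar\kappa(\cdot,0)=\kappa_0$ has a positive self-similar solution on $\{0\le\sigma\le1\}$ such that:*

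*(a) $K=\tau^{nM}\bar\kappa$ satisfies $|K-K_0|\le2\eta K_0$ for $\eta\le\sigma\le1$, and $|K_\sigma-K_0'|\le C\sqrt\eta$ for $\frac12\le\sigma\le\frac56$, with $C$ absolute.*

*(b) For some $\theta>0$, $x^{-M}\bar\kappa(x',\tau)$ is holomorphic and bounded away from $0$ and $\infty$ on $|x'-x|<\theta x$, $|\arg\tau|<\theta$, $x|\tau|^n<0.9$. There, $|\partial_\zeta^i\bar\kappa|\le Cx^ME^ii!^2$ for some $E$.*

*Proof.* **Barriers.** Let $\mathcal P(\kappa)=\kappa^{-3}\kappa_\tau-\kappa_{xx}$. For $\kappa=\tau^{-nM}K(\sigma)$, it has the sign of
$$-\tfrac{1+2n}3K+n\sigma K'-K^3K''. \tag{6}$$
Since $\sigma K_0'/K_0$ is bounded below on $(0,1]$, the choice $K_+=(1+\eta)K_0$ gives a supersolution $\kappa_+$ for small $n$.

Fix $\sigma_*\ll\eta^2$ and put $K_-=(1-\eta)K_0(\sigma-\sigma_*)$ for $\sigma\ge1.2\sigma_*$. Continue it to the left by $K''=-(1-\eta)^3\chi/(3K^2)$, where $\chi$ drops from $1$ to $0$ between $1.2\sigma_*$ and $1.1\sigma_*$. On $[1.1\sigma_*,1]$, (6) is negative for small $n$. Further left, the function is affine and vanishes at a positive point.

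To the left of the point where $\sigma K'/K=M$, replace it by the tangent power $c\sigma^M$. Smooth this junction by averaging over small dilations of mean one. This preserves the affine part, convexity, and $\sigma K'\le MK$, so (6) is nonpositive there too. We obtain a smooth subsolution $\kappa_-$ that equals $c_nx^M$ for small $\sigma$.

**Comparison.** Let $\kappa_1,\kappa_2$ be self-similar, with $\mathcal P(\kappa_1)\le\mathcal P(\kappa_2)$, $\kappa_1\le\kappa_2$ at $\sigma=1$, and $\kappa_1<\kappa_2$ at $\tau=0$. By Kato's inequality,
$$I(\tau)=\int x\,(\kappa_2^{-2}-\kappa_1^{-2})_+\,dx$$
is nonincreasing. But $I(Q^{-1/n}\tau)=Q^{2-2M}I(\tau)$ and $M>1$. Hence $I=0$, and $\kappa_1\le\kappa_2$.

**Existence.** For $0\le\vartheta\le1$, consider self-similar solutions of
$$\mathcal P(\kappa)=(1-\vartheta)\mathcal P(\kappa_-),\qquad \kappa(\cdot,0)=(1-\vartheta)c_nx^M+\vartheta\kappa_0,\qquad \kappa=\kappa_-\text{ at }\sigma=1.$$
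For $\vartheta=0$, $\kappa_-$ is a solution.

The linearization $w\mapsto(\kappa^{-3}w)_\tau-w_{xx}$ is Fredholm of index zero on self-similar parabolic Hölder spaces. Indeed, adding the compact term $Cx^{-2}w$, with $C$ large, makes it invertible by the maximum principle. It is also injective: a kernel element vanishes to infinite order at $\tau=0$, so the comparison argument applies to $\int x\kappa^{-3}|w|\,dx$. The set of solvable $\vartheta$ is therefore open.

For $\vartheta>0$, comparison gives $\kappa_-\le\kappa\le\kappa_+\le Cx^M\zeta^{-1/3}$. Let $S=1+\sup x^{-M}\kappa$, fix $x$, and put $\kappa_1=\sup_{(0,2x]}\kappa_0$. Define
$$F'=\tfrac c2(\kappa_1^{-2}-F^{-2}),\qquad F(0)=2\kappa_1,\qquad c=CSx^{3M-1}.$$
The wave $F(x'-3x/2+c\tau)$ solves $\mathcal P=0$. It exceeds $\kappa_1$ everywhere and exceeds $S(2x)^M$ at $x'=2x$. The ordinary maximum principle gives $\kappa(x,\tau)\le2\kappa_1$ for $\zeta\le1/(CS)$. Hence $S\le C+CS^{1/3}$, so $S$ is bounded. Krylov–Safonov and Schauder estimates now give closedness, and we reach $\vartheta=1$.

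Part (a) follows from the barriers, interior $C^2$ estimates in the variables $(\sigma,\log\tau)$, and interpolation.

**Analyticity.** Let $\chi=1$ for $\sigma\le0.95$ and $\chi=0$ near $\sigma=1$. The function $\bar\kappa(e^{a+b\chi}x,e^{-a/n}\tau)$ solves a self-similar problem on the same region, and that problem depends analytically on $(a,b)$. The implicit function theorem extends the function to small complex $(a,b)$. This gives the holomorphy in (b).

For the derivative bound, scale to $x\asymp1$. Let $\kappa^{[i]}$ be the Taylor coefficients in $\tau$ at a point of the sector. On a disc about $x$ put
$$b_i=\frac1{i!}\sup \operatorname{dist}(\cdot,\text{boundary})^{2i}|\kappa^{[i]}|.$$
The equation and Cauchy's estimate give $b_{i+1}\le C\sum_{i_1+\dots+i_4=i}b_{i_1}\cdots b_{i_4}$. Hence $b_i\le CE^i$. ∎

## 4. The outer solution: statement and spaces

For large $x_0$ define
$$\Omega=\{x\ge x_0,\ 0\le\sigma\le\tfrac56\},$$
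$$\Omega_{\mathbb C}=\{(x,\tau):x\ge x_0,\ |\tau-\tau_1|<\eta^{-1}\tau_1^{1+n}\text{ for some }\tau_1>0\text{ with }\eta\le x\tau_1^n\le\tfrac45\}.$$

**Proposition 2.** *Given $N,m,\eta$ and $n\le n_0(\eta)$, there are a profile $\bar\kappa$ as in Lemma 1, a number $x_0$, and a real function $v$ on $\Omega$, holomorphic in $\tau$ on $\Omega_{\mathbb C}$, with the following bounds on $\Omega\cup\Omega_{\mathbb C}$ for $i+l\le m$:*
$$|v-\bar\kappa|+x|\partial^{i+1}(v-\bar\kappa)|\le Cx^{M-3/4},\qquad |\partial^i\partial_\tau^lv|\le x^C,\qquad|\partial^i\partial_\tau^l\mathcal E(v)|\le Ce^{-Nx}.$$
*Moreover, $|\tau\partial^iv_\tau|\le Cx^M$ on $\Omega_{\mathbb C}$.*

We first reduce the order of the equation. Use (5) repeatedly to eliminate from $\mathcal N$ all $x$-derivatives of order at least $6$. Each substitution either lowers the order or gains a factor $e^{-2x}$. This gives an expression $\mathcal N'$ of the same form, with $x$-derivatives of order at most $5$, such that
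$$\mathcal E':=A(\partial)v-\kappa^{-3}v_\tau-\mathcal N'=(1+P_1)\mathcal E+O(e^{-Nx}).$$
Here $P_1$ is a differential operator carrying a factor $e^{-2x}$. A finite Neumann series inverts $1+P_1$ to the same accuracy. The orders involved do not depend on $m$.

In place of the bound on $\mathcal E(v)$, it is therefore enough to prove
$$|\mathcal E'(v)|\le x^Ce^{-Nx}\quad\text{on }\Omega, \tag{7}$$
after enlarging $N$, then $m$, and doubling the radii in $\Omega_{\mathbb C}$. Interpolation with the polynomial bounds then controls the derivatives, and the two-constants theorem extends the bound to complex $\tau$. We make these enlargements now.

The remaining constants are chosen in the order $\delta,\ Q,\ s_0,\ C_*,\ G_0,\ x_0$.

### 4.1. A final profile with plateaus

Let $Q=R^4$ and $a_j=RQ^j$. Put
$$\kappa_0(x)=B\sum_{i\in\mathbb Z}\frac{Q^{Mi}}{1+(Q^i/x)^{2M}},$$
with $B$ large enough for Lemma 1. Then $0\le\kappa_0'/\kappa_0\le2M/x$. On $[1,Q]$ we have $\kappa_0\asymp B(1+(x/R^2)^{2M})$, with absolute constants. So $\kappa_0$ is comparable to a constant on each plateau $[a_j,Ra_j]$.

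Define
$$q=\kappa_0^{-3/2},\qquad y(x)=\int_x^\infty q\asymp x^{-1/(2n)},\qquad\Gamma_j=\delta/q(a_j).$$
For $x\ge a_j$, termwise differentiation gives $\kappa_0'/\kappa_0\le CM/(Ra_j)$. The bound $\kappa_0(x)\ge c\,\kappa_0(a_j)\max(1,x/(Ra_j))^M$ gives $y\le CRa_jq(a_j)$. Hence, with $C$ absolute,
$$q\Gamma_j\le\delta,\qquad \Gamma_j\,y\,|q'/q|\le CM\delta\qquad(x\ge a_j). \tag{8}$$

### 4.2. Gevrey functions

Let $\zeta_0=(5/6)^{1/n}$ and $\Sigma=\{|\arg\zeta|<\theta,\ |\zeta|<\zeta_1\}$, where $\zeta_1>\zeta_0$ and $\theta<\pi/8$. For $f$ holomorphic on $\Sigma$, put
$$[f]=\sup_i\sup_\Sigma\frac{|f^{(i)}|}{E^ii!^2}.$$

We shall shrink $\Sigma$ and increase $E$ finitely many times, by amounts depending only on $\bar\kappa$, and we keep the same notation. With this convention the class is stable under products, derivatives, and reciprocals of functions bounded away from zero. Its flat elements are the functions that are $O(e^{-c/|\zeta|})$.

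**Lemma 3.** *(a) For small $\rho$ there are linear maps $\mathcal R_\rho$ such that $\mathcal R_\rho f$ is also holomorphic on $|\zeta|<\rho$, is bounded there by $C[f]$, and satisfies $[\mathcal R_\rho f-f]\le Ce^{-c/\rho}[f]$. These bounds persist under $\rho\partial_\rho$.*

*(b) Suppose $f$ is also holomorphic and bounded by $S$ on $|\zeta|<\rho$. Then $f(\zeta)=\int e^{-\varsigma\zeta}d\mathfrak m(\varsigma)$ on $[0,\zeta_0]$, where $\mathfrak m$ consists of*

- *a density at most $C[f]e^{-|\varsigma|^{2/3}}$ on the imaginary axis, and*
- *densities at most $C([f]+Se^{-c/\rho})\,e^{-c(\sqrt{|\varsigma|}+\rho|\varsigma|)}$ on the rays $\arg\varsigma=\pm(\pi-\theta)/2$.*

*Proof.* Let $r_i=1/(eEi)$, and let $T_i$ be the Taylor polynomial of $f$ at $0$ of degree $i-1$. On $|\zeta|\le r_i$, both $T_{i+1}-T_i$ and (within $\Sigma$) $f-T_i$ are at most $e^{-i}[f]$.

Extend $f$ outside $\Sigma$ by $T_i$ on $r_{i+1}<|\zeta|<r_i$, and by zero elsewhere. Cauchy's formula applied to the jumps gives
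$$f(\zeta)=f_0(\zeta)+\int\frac{d\nu(w)}{\zeta-w},\qquad\int e^{c/|w|}d|\nu|\le C[f].$$
Here $f_0$ is holomorphic on $|\zeta|<\zeta_1$, and $\nu$ is supported in $|\arg w|\ge\theta$. For (a), multiply $\nu$ by a cutoff $\chi(|w|/\rho)$ that vanishes for $|w|\le2\rho$.

For (b), stop at the first $r_i\le\rho/2$, and keep $f$ itself inside that circle. The last jump is $O(Se^{-c/\rho})$, and now $|w|\ge c\rho$ on the support of $\nu$. Write
$$(\zeta-w)^{-1}=\int e^{-\varsigma(\zeta-w)}d\varsigma$$
along the ray in the same half-plane as $w$. There $|e^{\varsigma w}|\le e^{-c|\varsigma w|}$, which gives the second bound. Finally, multiply $f_0$ by a real cutoff of Gevrey order less than $3/2$ and take its Fourier transform. This gives the first bound. ∎

From now on $\rho=(\log x)^{-3/2}$, so $e^{-c/\rho}$ decays faster than every power of $x$. We put
$$\tilde v=\mathcal R_\rho\bar\kappa,\qquad a=\tilde v^{-3}.$$

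### 4.3. The weight

For $\operatorname{Re}\lambda\ge0$, put $G=y\sqrt{|\lambda|}$. If $\lambda\tau=\varsigma\zeta$, then $G\asymp\sqrt{|\varsigma|}$.

For $j\ge2$, let $s_j(x)\in[s_0,\frac1{20}]$ be a smooth nondecreasing function of $\Gamma_jy$, equal to $s_0$ for $\Gamma_jy\le j^2$ and to $\frac1{20}$ for $\Gamma_jy\ge j^3$. Spread the transition evenly in $\log y$. Then
$$|\partial s_j|=o(q/y)\quad\text{as }x\to\infty,\text{ uniformly in }j. \tag{9}$$

With $\Lambda(t)=(1/t-1)_+^3$, define
$$F_0=C_*\sqrt{|\lambda|},\qquad 
F_j=\Gamma_js_j+\Gamma_j\Lambda\Big(\frac{\operatorname{Re}\lambda}{s_j\Gamma_j^2}\Big)+\min\Big(\frac{|\lambda|}{\Gamma_j},\,C_*\sqrt{|\lambda|}\Big),$$
$$w_j=\min(1,qF_j),\qquad W_j(x,\lambda)=\int_x^\infty w_j\,dx',\qquad W=\min_{j=0,2,3,\dots}W_j.$$

**Lemma 4.** *For large $R$, small $s_0$ and large $x$:*

*(a) $W$ is subadditive in $\lambda$, and $0\le W\le C_*G$. Also $W_j(\lambda+\lambda')\le W_j(\lambda)+C_*y^2|\lambda'|/G$.*

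*(b) The measure in Lemma 3(b), written in the variable $\lambda$, satisfies*
$$\int(1+G^2)e^Wd|\mathfrak m|\le C([f]+Se^{-c/\rho}).$$

*(c) If $W_j(x,\lambda)<Nx$, then $qF_j\le N_1:=2(N+1)^{3M}$, and either $j=0$ or $x\ge a_j$.*

*Proof.* (a) The last term of $F_j$ is concave in $|\lambda|$ and nonincreasing in $j$, and $\Lambda$ is nonincreasing. Hence $F_j(\lambda+\lambda')\le F_j(\lambda)+F_i(\lambda')$ for $i\le j$. Truncation at $1$ and integration preserve this. Concavity also bounds the increment of $F_j$ by $C_*|\lambda'|/\sqrt{|\lambda|}$.

(b) On the imaginary axis, and for $G\le1$, use $W\le C_*G$. For $G\ge(\log x)^{7/4}$, use $C_*G=o(\rho G^2)$.

On the rest of the rays, fix a small $\epsilon$ and choose $j$ with $\sqrt{|\lambda|}/\Gamma_j\in(\epsilon Q^{-3M/2},\epsilon]$. Then $j\asymp\log x$ and $\Gamma_jy\le j^2$, so $s_j=s_0$ on $[x,\infty)$. Take $s_0=\epsilon^2Q^{-3M}\sin(\theta/2)$. The $\Lambda$ term then vanishes, and $W\le W_j\le2\epsilon G$. For small $\epsilon$, the decay in Lemma 3 absorbs this.

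(c) On the plateau $[a_j,Ra_j]$ we have $w_j\ge c\delta$ for large $j$, with $c$ absolute. If $R\ge CN/\delta$, it follows that $W_j\ge Nx$ for $x\le a_j$.

On $[x,(N+1)x]$, $q$ decreases by a factor at most $(N+1)^{3M}$, and by (9) $F_j$ decreases by a factor at most $2$. So $qF_j>N_1$ at $x$ would give $w_j=1$ on that whole interval, and hence $W_j\ge Nx$. ∎

### 4.4. The spaces

Let $\mathcal M$ consist of the functions $\int e^{-\lambda\tau}d\mathfrak m_x(\lambda)$ on $\Omega$. Let $\mathcal Y$ consist of the distributions $\int\delta_{x_1}(x)e^{-\lambda\tau}d\mathfrak m(x_1,\lambda)$ on $\Omega$. Their norms are the infima, over all representations, of
$$\sup_x\int e^Wd|\mathfrak m_x|\qquad\text{and}\qquad\int x_1^{7/4-M}e^Wd|\mathfrak m|.$$
By Lemma 4(a), $\mathcal M$ is a Banach algebra acting on $\mathcal Y$. Its norm dominates the supremum norm. Define $\mathcal Z$ like $\mathcal Y$, using only measures supported in $\{W\ge Nx\}$.

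By Lemma 4(b), the functions $x^{i-M-l/n}\partial^i\partial_\tau^l\tilde v$ and $x^M/\tilde v$ are bounded in $\mathcal M$. Moreover,
$$a/q^2=\int e^{-\lambda'\tau}d\mathfrak a_x,\qquad\int d\mathfrak a_x=1+O(x^{-10}),\qquad\int(1+y^2|\lambda'|)e^Wd|\mathfrak a_x|\le C. \tag{10}$$
The total variation of $\mathfrak a_x$ is bounded independently of $C_*$.

Put
$$D=(1+\partial/N)^m,\qquad Lu=D\big(A(\partial)u-(au)_\tau\big).$$
Write $u_i=x^{3/4-M+\min(i,1)}\partial^iu$, taken right-continuous in $x$. The Banach space $\mathcal X$ consists of functions that are holomorphic in $\tau$ on $\Omega_{\mathbb C}$ and have finite norm
$$\|Lu\|_{\mathcal Y}+\sum_{i\le m}\|x^{-1/2}q^2\partial^iu_\tau\|_{\mathcal Y}
+\sum_{i\le m+5}\Big(\sum_{l\le m}\|(q^2\partial_\tau)^lu_i\|_{\mathcal M}+\sup_{\Omega_{\mathbb C}}\big(|u_i|+|\tau\partial_\tau u_i|\big)\Big).$$

## 5. Construction of the outer solution

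**Lemma 5.** *The parameters can be chosen so that, for large $x_0$, every $g\in\mathcal Y$ admits $u\in\mathcal X$ and $g_0\in\mathcal Z$ with*
$$\|u\|_{\mathcal X}+\|g_0\|_{\mathcal Z}\le C\|g\|_{\mathcal Y},\qquad\|Lu+g_0-g\|_{\mathcal Y}\le\tfrac12\|g\|_{\mathcal Y}.$$
*The constant $C$ is independent of $x_0$.*

*Proof.* It suffices to treat an atom $g=\delta_{x_1}e^{-\lambda\tau}$ with error at most $1/3$, all sizes being measured relative to $x_1^{7/4-M}e^{W(x_1,\lambda)}$. The constructions are Borel in $(x_1,\lambda)$, so they can be integrated.

If $W(x_1,\lambda)\ge Nx_1$, take $g_0=g$. Otherwise choose $j$ with $W_j=W$ at $(x_1,\lambda)$, and put $b=q(x_1)\sqrt{|\lambda|}$. By Lemma 4(c) and (8),
$$b\le\max(\sqrt{\delta N_1},\,N_1/C_*),$$
which we make small. Note that $G\asymp bx_1$. The notation $o(1)$ refers to $G_0\to\infty$ and then $x_0\to\infty$.

In Cases A and B we use functions $\varphi(x)e^{-\lambda\tau}$ and estimate them with $W_j\ge W$. This means that $\varphi$ is measured with the weight
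$$\exp\Big(-\int_{x_1}^xw_j\Big). \tag{11}$$

Let $\mathcal G$ be the fundamental solution of $DA(\partial)$ that equals $x+c+O(e^{-x})$ for $x>0$ and is $O(e^{3x/2})$ for $x<0$.

### Case A: $G\ge G_0$ and $F_j\ge C_*\sqrt{|\lambda|}$

Here $w:=w_j(x_1,\lambda)\ge C_*b/N_1$. Take $\varphi=\mathcal G(x-x_1)$, cut off at distance $x_1/\sqrt G$. On this interval, the weight (11) is at most $e^{-w|x-x_1|/2}$ to the right of $x_1$ and at most $e^{|x-x_1|}$ to the left. So the cutoff error is $o(1)$, and the weighted $L^1$ norms of $\varphi$ and its derivatives are $O(w^{-2})$.

Split the integral in (10) at $y^2|\lambda'|=G/C_*$ and use the two inequalities for $\lambda+\lambda'$ in Lemma 4(a). This shows that multiplication by $a/q^2$ costs a factor at most $C+o(1)$, with $C$ independent of $C_*$. Derivatives falling on $a$ gain $x_1^{-1}$ or $G^{-2}$. The error $D(au)_\tau$ is therefore at most
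$$Cb^2/w^2+o(1)\le CN_1^2/C_*^2+o(1).$$
This is small for large $C_*$.

With the weight (11), $\varphi=O(x_1)$ and its derivatives are $O(1)$. On $\Omega_{\mathbb C}$ we have $|e^{-\lambda\tau}|\le e^{CG}$, whereas $W_j\ge cC_*G$. Hence $\|u\|_{\mathcal X}\le C$.

### Case B: $G\ge G_0$ and $F_j<C_*\sqrt{|\lambda|}$

Now $j\ge2$. Write $\Gamma=\Gamma_j$, $s=s_j$ and $\omega=\lambda/\Gamma^2$. Then $\omega$ lies in a fixed compact subset of $\{\operatorname{Re}\omega>0\}$, and $G\asymp\Gamma y$.

The polynomial
$$P(b')=(1+b'/N)^m\big(A(b')+\lambda q^2\big)$$
has two small roots, $b_\pm(x,\lambda)=\pm iq\sqrt\lambda\,(1+O(b))$. With the weight (11), the mode $\exp\int b_\pm$ grows at the rate $q\Gamma H_\pm$, where
$$H_\pm=\frac{\operatorname{Re}b_\pm-w_j}{q\Gamma}.$$

**Step 1: the zeros of $H_\pm$ are regular.** Outside the set $\{|\omega|\le9,\ \Lambda(\operatorname{Re}\omega/s)\le9\}$ we have $H_\pm\le-2$. Near that set, put $\omega_1=\operatorname{Re}\omega$ and $\omega_2=\operatorname{Re}(\pm i\sqrt\omega)$. These are smooth coordinates, and $|\omega|=\omega_1+2\omega_2^2$. So, in $C^2$,
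$$H_\pm=(\omega_2-2\omega_2^2)-\big(\omega_1+\Lambda(\omega_1/s)\big)-s+O(q\Gamma).$$
The main term is concave in $(\omega_1,\omega_2)$. At $(s,\frac14)$ it equals $\frac18-2s>0$. It therefore has no critical point on its zero set, and $|H_\pm|+|\nabla_\omega H_\pm|\ge c$ when $q\Gamma$ is small.

The dependence of the constants here and in Steps 2 and 3 matters.

- If $s(x_1)=\frac1{20}$, they depend only on $N$ and $m$. By (8), we can make $q\Gamma$ and $\Gamma y|q'/q|$ as small as needed by choosing $\delta$ before $Q$.
- If $s(x_1)<\frac1{20}$, they may also depend on $s_0$. But then $\Gamma y\le j^3\le C(\log x_1)^3$, so both quantities are $o(1)$.

**Step 2: averaging away from the zeros.** For $\omega$ in the set above, let $\varpi=(\Gamma y)^{-1/2}$ and $p_0=2\partial_\omega W_j(x_1,\lambda)$. The mean value property gives the exact identity
$$e^{-\lambda\tau}=\frac1{\pi\varpi^2}\int_{|\omega'-\omega|<\varpi}e^{-p_0(\omega'-\omega)}\,e^{-\Gamma^2\omega'\tau}\,d^2\omega'. \tag{12}$$

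On this disc the truncation in $w_j$ is inactive for $x\ge x_1$, and $|\nabla^2_\omega W_j|\le C\Gamma y$. The factor $e^{-p_0(\omega'-\omega)}$ cancels the linear part of $W_j$. So every atom on the right of (12) has size at most $C$.

By Step 1, the points where $\min_\pm|H_\pm(x_1,\omega')|<\vartheta\varpi$ fill at most a fraction $C\vartheta$ of the disc. We leave those atoms as an error, and fix $\vartheta$ so that this error is at most $1/10$. It remains to treat atoms with $|H_\pm|\ge\vartheta\varpi$ at $x_1$.

**Step 3: solving with $a$ replaced by $q^2$.** Let $d=K_1/(q\Gamma\varpi)=O(x_1/\sqrt G)$, with $K_1$ large in terms of $\vartheta$. Where $H_\pm\le-2$ at $x_1$, it stays below $-1$ on $|x-x_1|\le d$. For the other atoms, by (8) and (9), its variation on this interval is at most
$$CK_1\varpi\big(\Gamma y|q'/q|+o(1)\big)\le\vartheta\varpi/2.$$
So each $H_\pm$ keeps its sign.

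Start from a fundamental solution of $P(\partial)$ with coefficients frozen at $x_1$. Place the modes of the roots near $2$ and $4$ on the left, and those near $-2$ and $-N$ on the right. For each small root use
$$\frac{\exp\int_{x_1}^xb_\pm}{P'(b_\pm)|_{x_1}}\times\begin{cases}\mathbf 1_{x>x_1}&\text{if }H_\pm<0,\\-\mathbf 1_{x<x_1}&\text{if }H_\pm>0.\end{cases}$$

We have $|P'(b_\pm)|\asymp b$ and $\partial b_\pm=O(b/x_1)$. So the jumps of the derivatives at $x_1$ differ from the frozen ones by $O(1/x_1)$. Correct them by a cut-off polynomial of that size on $[x_1,x_1+1]$. Then cut off at distance $d$, and call the result $\varphi$.

With the weight (11), every mode decays away from $x_1$. Hence
$$D\big(A(\partial)+\lambda q^2\big)\varphi=\delta_{x_1},$$
up to an error $Ce^{-K_1\vartheta/8}+o(1)$ from the cutoff and an error $O(d/x_1)=o(1)$ from the variation of the coefficients.

The weighted sizes are $\varphi=O(1/b)$ and $\partial^i\varphi=O(1)$ for $1\le i\le m+5$. Thus $q^2\partial^iu_\tau$ has size $O(bd)=O(\sqrt G)=O(\sqrt{x_1})$. On $\Omega_{\mathbb C}$ we have $|e^{-\lambda\tau}|\le e^{CG-cG^2}$. These give the required bounds in $\mathcal X$.

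**Step 4: restoring $a$.** If $y^2|\lambda'|\le G/2$, Cauchy's formula gives
$$e^{-\lambda\tau}(e^{-\lambda'\tau}-1)=\frac1{2\pi i}\oint_{|\lambda''|=G/y^2}\frac{\lambda'\,e^{-(\lambda+\lambda'')\tau}}{\lambda''(\lambda''-\lambda')}\,d\lambda''.$$
The radius is $|\lambda|/G\ll\operatorname{Re}\lambda$, and $W_j$ changes by $O(1)$ on this circle. So multiplication by $e^{-\lambda'\tau}-1$ costs a factor $Cy^2|\lambda'|/G$. For larger $\lambda'$, use subadditivity.

By (10), multiplication by $a/q^2-1$ therefore costs $C/G$. Derivatives of $a$ again gain $x_1^{-1}$ or $G^{-2}$. Replacing $q^2$ by $a$ thus produces an error $O(\sqrt G/G)=o(1)$.

### Case C: $G\le G_0$

Let $x_1/Q^J\in[1,Q]$. First take $u=\mathcal G(x-x_1)e^{-\lambda\tau}$, cut off at distance $\epsilon x_1$. Up to an error $C(G_0)\epsilon^2$ and an error tending to zero with $1/x_0$, this replaces the atom by a source $Q^{-J}\phi(x/Q^J)e^{-\lambda\tau}$ with $\phi\in C_c^\infty(0,\infty)$. For fixed $\epsilon$, the rescaled sources $g$ form a compact family.

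Put $L_0U=U_{xx}-(\bar\kappa^{-3}U)_\tau$.

*Claim.* For each such $g$ there is a function $U$, smooth and compactly supported in $x\in(0,\infty)$ with values in the Gevrey class, for which $\int x^{7/4-M}[L_0U-g]\,dx$ is arbitrarily small. The sector and the constant $E$ do not depend on $g$ or on the accuracy.

Assume the claim. By compactness, finitely many functions $U$ suffice. Apply $L$ to $Q^J\mathcal R_\rho U(x/Q^J,\zeta)$. The operator $L_0$ is scale covariant, and the other terms of $L$ contribute $O(Q^{-J})$. Lemmas 3(a) and 4(b) then give the desired error and norm bounds.

*Proof of the claim.* Expand $e^{-\lambda\tau}$ in its Taylor series, and convolve in $\log x$ with a Gaussian. We may thus assume that $g=\phi(x)\zeta^i$, with $\phi$ entire in $\log x$ and rapidly decreasing in horizontal strips.

Solve $\Phi_\tau=(\bar\kappa^3\Phi)_{xx}-g$, $\Phi(0)=0$, as a formal series $\sum\Phi_l(x)\zeta^l$. The induction at the end of the proof of Lemma 1, now linear, gives $|\Phi_l|\le C(x)E^ll!$. Here $C(x)$ decreases rapidly at $0$ and $\infty$, and $E$ does not depend on $g$. For small fixed $t_0$, the truncated Borel–Laplace transform
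$$\Phi^\flat=\zeta^{-1}\int_0^{t_0}e^{-t/\zeta}\sum_l\Phi_l\,\frac{t^l}{l!}\,dt$$
is Gevrey and has this Taylor series (the Borel–Ritt theorem [19]). Hence $g_1=g-L_0(\bar\kappa^3\Phi^\flat)$ is flat, and $|g_1|\le C(x)e^{-c/|\zeta|}$.

It follows that $g_1$ is approximated, in the norm of the claim, by $g_2=\chi(x)e^{-(\tau_0/\tau)^2}g_1$, with $\tau_0$ small and $\chi$ compactly supported.

Let $\mathcal I$ denote double integration in $x$ from $0$. The series
$$U_2=\sum_{l\ge0}(\mathcal I\partial_\tau\bar\kappa^{-3})^l\,\mathcal Ig_2$$
solves $L_0U_2=g_2$. By Cauchy's estimate on discs of radius $c|\tau|$, its $l$-th term is at most
$$C\,\frac{x^{2l+2}}{(2l+2)!}\Big(\frac{Cl}{|\tau|}\Big)^le^{-c\tau_0^2/|\tau|^2}.$$
Thus $|U_2|\le Cx^2\exp(Cx^2/|\tau|-c\tau_0^2/|\tau|^2)$. Since $x\le|\tau|^{-n}$ and $n<1/2$, this is $O(e^{-c'/|\tau|^2})$. So $U_2$ is Gevrey with any constant $E$, vanishes for small $x$, and decreases rapidly as $x\to\infty$. A wide cutoff in $x$ of $\bar\kappa^3\Phi^\flat+U_2$ proves the claim, and with it the lemma. ∎

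**Proof of Proposition 2.** Put $v=\tilde v+u$, and write
$$D\mathcal E'(v)=D\mathcal E'(\tilde v)+Lu+\mathcal Q(u).$$
Since $\bar\kappa$ solves the first equation of (3), $x^{3-M}D\mathcal E'(\tilde v)$ is bounded in $\mathcal M$. Hence $\|D\mathcal E'(\tilde v)\|_{\mathcal Y}\le Cx_0^{-1/4}$.

With $\tilde\kappa=(1-\partial/4)\tilde v$, we have
$$-\mathcal Q(u)=D\Big[(\kappa^{-3}-a)u_\tau+(\kappa^{-3}-\tilde\kappa^{-3}+3\tilde v^{-4}u)\tilde v_\tau+\mathcal N'(v)-\mathcal N'(\tilde v)\Big].$$
On the unit ball of $\mathcal X$, the following hold in $\mathcal M$, with $m$ derivatives in $x$:

- the coefficient of $u_\tau$ is $O(q^2x^{-3/4})$;
- the second term is $O(x^{M-7/2})$;
- the difference of the $\mathcal N'$ terms is $O(x^Ce^{-2x})$.

The same estimates hold for differences. So $\mathcal Q$ maps this ball to $\mathcal Y$ with Lipschitz constant $O(x_0^{-1/4})$.

Start from $u=0$ and apply Lemma 5 repeatedly to the current residual. For large $x_0$, the residual decreases by a factor $3/4$ at each step. In the limit, $\|u\|_{\mathcal X}\le1$ and $D\mathcal E'(v)\in\mathcal Z$. Taking real parts at each step keeps $v$ real.

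The causal fundamental solution of $D$ is a multiple of $x_+^{m-1}e^{-Nx}$. Integrating from $x_0$ therefore gives (7). The other bounds follow from the norm of $\mathcal X$. ∎

## 6. The core

We return to the values of $N$ and $m$ in the statement of Proposition 2. Take $N=100(k+3)$, then $m$ large, then $\eta$ small, and then $n\le\min(\eta,n_0(\eta))$. Put $X=\tau^{-n}$ and $\kappa_*=\tau^{-nM}$, so that $\kappa_*^3=X^2/\tau$.

**Proposition 6.** *For small $\tau>0$ there are $\xi(\tau)\in[X/2,3X/4]$ and a function $v^c$ on $x\ge x_0$ with the following properties. Put $\ell=r+e^{-\xi}$. The associated $h$ and $\mathbf J$ satisfy $h(0,\tau)=\kappa_*e^{-2\xi}$, $h\ge c\ell^2$, and*
$$|\nabla^i\partial_\tau^lh|\le\ell^{2-i}|\log\ell|^C,\qquad|\nabla^i\partial_\tau^l\mathbf J|\le\ell^{3-i}|\log\ell|^C,$$
$$\big|\nabla^i\partial_\tau^l\big(r^{-3}\mathcal E(v^c)e_r\big)\big|\le C\ell^{N/40-3-i},$$
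*up to any prescribed order if $m$ is large. As $\tau\to0$, $v^c-v$ and its derivatives up to that order tend to zero locally uniformly in $x$.*

*Proof.* In the contraction estimates below, the constants $C$ depend only on $N$ and $m$. The notation $o(1)$ refers to $X\to\infty$. Put $\eta_1=\eta^{1/3}$.

**The equation.** Treat $\xi$ as an independent variable, and put $\varepsilon=\kappa_*e^{-2\xi}$. We seek
$$v^c=\hat v(x,\tau,\xi)+2\varepsilon e^{2x},\qquad \xi_\tau=f(\tau,\xi).$$
Then $h=\varepsilon+r^2\hat\kappa$, where $\hat\kappa=(1-\partial/4)\hat v$. The time derivative becomes $\partial_\tau+f\partial_\xi$, in $\mathcal N$ as well. Since $A(2)=0$, we have $\mathcal E(v^c)=A(\partial)\hat v-S$, where
$$S=(\hat\kappa+\varepsilon e^{2x})^{-3}(\partial_\tau+f\partial_\xi)v^c+\mathcal N(v^c).$$

Let $\Theta=\pi^{-1/2}\int_{-\infty}^{x-4X/N}e^{-t^2}dt$. We solve, approximately,
$$A(\partial)\hat v=\Theta S+(1-\Theta)A(\partial)v. \tag{13}$$
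At a cost $O(e^{-cX^2})$, we may cut off $\Theta$ to $x\ge2X/N$, and $1-\Theta$ to $x\le8X/N$.

Fix a real centre $(\tau_1,\xi_1)$ with $|\xi_1/X-\frac23|\le2\eta_1$. We work on the polydisc
$$|\tau-\tau_1|<\frac{\tau_1}{\eta X},\qquad|\xi-\xi_1|<\frac1{10}.$$
On it $\Theta$ is bounded, because $n\le\eta$. Also $|v|\asymp|\kappa_*|$ for $2X/N\le x\le\xi_1+1$.

Let $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. Put
$$v^0=v(\xi_1,\tau)+\chi(x-\xi_1)\big(v-v(\xi_1,\tau)\big),\qquad\hat v=v^0+d.$$
Then (13) reads $A(\partial)d=\Theta\,(S-A(\partial)v^0)$.

**The linear inverse.** Put $\varrho=e^{\xi_1-x}$, and view functions of $\varrho\le1$ as radial functions on the unit disc. For $m'$ somewhat smaller than $m$, define
$$\|g\|=\sup_{x\le\xi_1+1}\ \sum_{i\le m'}\varrho\,|\partial^ig|+\|\varrho^{-4}g\|_{C^{m'}(\varrho\le1)}.$$
Let $\|d\|'$ be the same norm without the factor $\varrho^{-4}$, applied to both $d$ and $\partial d$.

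If $\int g\,dx=0$, then $A(\partial)d=g$ has a unique solution with $\|d\|'\le C\|g\|$. To see this, invert the factors $\partial,\partial,\partial+2$ from $-\infty$ and the other three from $+\infty$. This gives the bound for $x\le\xi_1+1$.

For $\varrho\le1$, compare with the solution obtained by inverting all six factors from $+\infty$. That solution is $\varrho^4$ times an integral of dilations of $\varrho^{-4}g$, so it is regular. The two solutions differ by a combination of $1$, $\varrho^2$ and $x$, and the coefficient of $x$ is $\int g=0$.

**The iteration.** Let $\kappa_1=v(\xi_1,\tau_1)$ and
$$B_0=-4\varepsilon e^{2x}(\kappa_1+\varepsilon e^{2x})^{-3},\qquad\text{so that}\qquad\int B_0\,dx=-\kappa_1^{-2}.$$
Write $\Theta(S-A(\partial)v^0)=fB_0+g[d,f]$, and iterate
$$f^{\rm new}=\kappa_1^2\int g[d,f]\,dx,\qquad A(\partial)d^{\rm new}=f^{\rm new}B_0+g[d,f]. \tag{14}$$
For now, freeze $\mathcal N$ at its value for $(d,f)=(0,0)$.

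By Proposition 2, the only contribution to $g[0,0]$ that is not $o(\kappa_*/X)$ is $-A(\partial)v^0$ on $[\xi_1,\xi_1+1]$. In particular, $\mathcal E(v)=O(e^{-2X})$ on the support of $\Theta$. Lemma 1(a) gives
$$\|g[0,0]\|\le C\eta_1|\kappa_*|/X,\qquad\int g[0,0]\,dx=v_x(\xi_1,\tau)+o(\kappa_*/X). \tag{15}$$

Use the norm $\sup(\|d\|'/|\kappa_*|+|f|/|\kappa_*|^3)$, on a ball of radius $C\eta_1/X$. Shrink the polydisc by a fraction $1/J$ at each step. The terms of $g$ that lose derivatives are $\kappa_*^{-3}(\partial_\tau d+f\partial_\xi d)$, times bounded coefficients. By Cauchy's estimate, their Lipschitz constant is at most $C(\eta+\eta_1)J/X$. All other terms have Lipschitz constant $o(1)$.

For any constant $C_1$ depending on $N$ and $m$, we may therefore take $J=C_1X$ and then $\eta$ so small that (14) contracts by $1/2$. After $2NX$ steps the error is $O(e^{-NX})$, and only a fraction $2N/C_1$ of the polydisc has been lost.

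Now update the frozen term $\mathcal N$ and repeat. By Section 2, a change in $(d,f)$ changes $\|\Theta\mathcal N\|$ by at most $X^{O(1)}e^{-4X/N}$ times as much. This estimate loses a fixed number of spatial derivatives and a fixed small fraction of the polydisc. For $\varrho\le1$ it follows from the Cartesian form of $\mathbf P_{k+2}-\mathbf P_0$, a radial field of weight at least $-1$.

After $N^2$ updates, with $m$ and $C_1$ large enough, (13) holds up to $O(e^{-NX/2})$ on nine tenths of the polydisc. By (15), at real points,
$$f=\tau^{-1-n}\big(K^2K_\sigma|_{\sigma=\xi/X}+O(\eta_1^2)+o(1)\big). \tag{16}$$

**Patching.** Take two centres within a tenth of the radii of each other. Their functions $v^0$ differ by $O(\eta_1\kappa_*/X)$ in $\|\cdot\|'$. Equation (13) does not depend on the centre, so both solutions are approximate fixed points of the same iteration. The contraction estimates, applied to their difference, show that they agree to $O(e^{-NX/3})$ on the half-size polydisc.

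A partition of unity in the real variables $(\tau,\xi)$ has derivatives of size $X^{O(1)}$. It gives global functions $\hat v$ and $f$ that solve (13) up to $O(e^{-NX/4})$, with derivatives.

**The trajectory.** For $\sigma=\xi\tau^n$, the equation $\xi_\tau=f$ and (16) give
$$\tau\sigma_\tau=n\sigma+K_0^2K_0'(\sigma)+O(\sqrt\eta)+o(1).$$
The right side is positive at $\frac23-\eta_1$ and negative at $\frac23+\eta_1$. So the interval between these points is invariant as $\tau$ increases. Start solutions in it at times tending to zero, and pass to a subsequence. This yields $\xi(\tau)$ for all small $\tau>0$.

**The bounds.** For $x\ge8X/N$, equation (13) says that $\mathcal E(v^c)=O(e^{-NX/4})$ in the norm $\|\cdot\|$, while $\ell\ge e^{-X}$.

For $x\le8X/N$, the difference $v^c-v$ and its derivatives are $X^{O(1)}e^{x-\xi}=O(e^{-X/3})$. Hence, in that region,
$$\mathcal E(v^c)=\mathcal E(v)+O(e^{-X/4})=O(e^{-Nx/32}).$$

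The bounds for $h$ and $\mathbf J$ follow from $V=\varepsilon r^2/2+r^4\hat v/4$, from the bounds on $v$, and from the bounds on $d$ and $f$ together with Cauchy's estimate. ∎

## 7. Proof of the theorem

Decrease $r_*$ so that the disc of that radius embeds in $\mathbb T^2$. Proposition 6 gives $V=r^4v^c/4$ for $r\le r_0$ and $t<T$ close to $T$. For $r>0$, $V$ and all the derivatives we need have limits at $t=T$.

After decreasing $r_0$, extend $V(\cdot,T)$ to a function $V_T$ of the same regularity, with $V_T'>0$ for $r>0$ and $V_T=h_*r^2/2$ for $r\ge r_*/2$. Replace $V$ by $V_T+\chi(r)(V-V_T)$, where $\chi=1$ near $0$ and $\chi$ is supported in $r<r_0$. For $t$ near $T$, the height remains positive. At earlier times, join this function to $h_*r^2/2$ by a smooth convex combination, which also preserves positivity.

Section 2 now gives an exact solution of (1), with the force (4). The construction is local in $(\mathbf r,t)$, so item 1 holds.

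The force is a polynomial in $z$. Extend it to $z\in\mathbb R$ by multiplying by $\chi(z/h)$, where $\chi\in C_c^\infty$ equals $1$ on $[0,1]$. Each derivative costs at most $\ell^{-2}|\log\ell|^C$. Since $N/40-3>2k+2$, formulas (4) and (5) and Proposition 6 give
$$|\partial_{t,\mathbf r,z}^{\,i}\mathbf f|\le C\ell\qquad(i\le k)$$
near $(r,t)=(0,T)$. There $\ell\to0$. So $\mathbf f$, extended by zero on that line, is of class $C^k$ on $[0,T]\times\mathbb T^2\times\mathbb R$.

Item 2 follows from $h(0,t)=\tau^{-nM}e^{-2\xi}$ with $\xi\asymp\tau^{-n}$, and from $h(\mathbf r,T)=r^2\kappa_0(x)(1+o(1))$.

Finally, up to powers of $|\log\ell|$,
$$|\mathbf u|+|\partial_t\mathbf u|\lesssim\ell,\qquad|\nabla\mathbf u|+|\nabla^3h|\lesssim\ell^{-1},\qquad|\nabla^2h_t|\lesssim1,\qquad h\lesssim\ell^2.$$
In particular, $h$ is bounded in $W^{3,p}$ for every $p<2$, and hence in $H^s$ for every $s<3$. These bounds give item 3. ∎
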